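\documentclass[reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hp}{\mathbb H}
\newcommand{\Hm}{\mathcal H^1}
\newcommand{\Le}{\mathcal L}
\newcommand{\Q}{\mathcal Q}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Cleavage for crystalline Griffith energies]{Cleavage along crystallographic lines for minimizers of crystalline Griffith energies}
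\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study local minimizers of the two-dimensional anti-plane Griffith energy whose surface density is a crystalline norm, as is the case for continuum limits of lattice models. We show that the crack is a locally finite network of Lipschitz arcs and that, wherever the adjacent material is stressed, it consists of straight segments in crystallographic directions. Corners can accumulate at most at a discrete set of points. No assumption is made on the domain, the loading, or the topology of the crack. The proof of faceting rests on an instability of the elastic energy under shears which leave the surface energy unchanged.
\end{abstract}

\maketitle

\section{Introduction}

In the theory of {\sc Griffith} \cite{Gri}, a crack forms when the elastic energy it releases pays for the new surface. {\sc Francfort and Marigo} \cite{FrMa} turned this principle into a minimization problem in which the crack path is one of the unknowns. In a single crystal the cost of a surface depends on its orientation, and such materials are observed to \emph{cleave}: they break along flat lattice planes, even if the loading singles out a different direction. One would like to know whether energy minimization alone accounts for this behavior.

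For an isotropic body under anti-plane shear, the energy is the homogeneous functional of {\sc Mumford and Shah} \cite{MS}, and the geometry of minimizing cracks is by now well understood. They are essentially closed \cite{DCL} and smooth outside a small set, see \cite{Bon} and the monographs \cite{AFP, Dav, DLF}. The Mumford--Shah conjecture, according to which they are locally finite networks of $C^1$-arcs, has recently been proved by {\sc Deangelis} \cite{Dea}, see also \cite{OAI}.

Lattice models lead to a different surface energy. Its density is a \emph{crystalline} norm, i.e., a norm with a polygonal unit ball, see \cite{Cha} for the square lattice, \cite{FS3} for the triangular lattice, and \cite{Neg} for finite element meshes. Such a density is neither smooth nor strictly convex, and the $\eps$-regularity theorems of the isotropic theory do not apply. To our knowledge, the available results on minimizers are those shared by all quasiminimizers, such as closedness, density bounds, and uniform rectifiability \cite{BL, Dav, FF}. Cleavage has been established by {\sc Friedrich and Schmidt} \cite{FS1, FS2} for vectorial models in a uniaxial tension test, by a slicing argument adapted to that experiment. More is known for crystalline perimeters. In the plane, almost minimal boundaries are Lipschitz curves \cite{ANP}. In the presence of an external or a Riesz potential, their tangent is crystallographic almost everywhere outside a level set of the potential \cite{BCT, FiMa}. The aim of this paper is to describe minimizing cracks for an arbitrary crystalline density and arbitrary loading.

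We consider local minimizers of
\begin{equation}\label{eq:intro}
\int_\Omega |\nabla u|^2 \dd x + \int_{J_u} \varphi(\tau) \dd\Hm ,
\end{equation}
where $\Omega\subset\R^2$ is open, $J_u$ is the jump set of the displacement $u$, $\tau$ is its unit tangent, and $\varphi$ is a crystalline norm. The vertices of the unit ball of $\varphi$ define the \emph{crystallographic directions}. Our main result (Theorem \ref{th:main}) has three parts. First, the crack is a locally finite network of Lipschitz arcs. Secondly, near each of its points outside a discrete set, either the material is unstressed on both sides, or the crack consists of one or two crystallographic segments. Thirdly, at a crack tip the crack has a crystallographic direction and Griffith's criterion holds. In particular, a crack which does not break the body into pieces has a crystallographic tangent at all but countably many points.

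The surface energy by itself does not explain this. A curve whose tangent stays between two consecutive crystallographic directions costs exactly as much as a staircase with the same endpoints, and any such curve does occur as a minimizing crack between two unstressed pieces. Faceting is instead a second order effect of the \emph{elastic} energy. We shear the crack along one crystallographic direction in a way that preserves its surface energy. In conformal coordinates, the second variation of the elastic energy along this shear is then, up to lower order terms, the negative of a weighted $H^{1/2}$-seminorm. The weight is a derivative of the displacement, and we show that it has a sign for a suitable choice of the direction. A negative second variation for smooth cracks underlies the analysis in \cite{CMM}, where it competes with the stiffness of the length term. Here there is no such stiffness, but the curve is merely Lipschitz and the admissible variations depend on the curve itself.

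To apply this argument, we first have to show that the crack consists of arcs. We exclude bounded components in blow-up limits by the translation argument of \cite{Dea}, which does not see the anisotropy, and we use the monotonicity formula of {\sc Bonnet} \cite{Bon}. The usual way back from the limits to the minimizer is $\eps$-regularity. We replace it by a topological argument based on a John condition, in the spirit of \cite{Dav}. It shows that the infinite jumps of a limit are already realized by separating curves in the approximating cracks. The Lipschitz property then follows from the continuity of a Cahn--Hoffman vector field \cite{HC}.

We point out what is not proved. We do not exclude that corners accumulate at the points of the discrete exceptional set. Moreover, our results concern the interior of $\Omega$, and the use of holomorphic functions restricts them to the scalar planar case.

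In Section \ref{sec:model} we introduce the model and state the main result. Section \ref{sec:prel} collects facts on harmonic conjugates, inner variations, and blow-up sequences. In Section \ref{sec:structure} we classify the blow-up limits, determine the topology of the crack, and prove the main result. The key ingredient is a faceting theorem, whose proof is the subject of Section \ref{sec:facet}.

\section{Model and main results}\label{sec:model}

\subsection*{Crystalline surface energies}
We identify $\R^2$ with $\C$ and write $a^\perp=ia$. By $B_r(x)$ we denote open discs, with $B_r=B_r(0)$. An \emph{arc} is a homeomorphic image of a compact interval.

Let $\varphi$ be a norm on $\R^2$ whose unit ball is a polygon. A unit vector is \emph{crystallographic} if it points to a vertex of this polygon, and a segment is crystallographic if its direction is. The convex cone spanned by two consecutive crystallographic directions is called a \emph{sector}. Note that $\varphi$ is linear on each sector. The model cases are
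\[
\varphi(\tau)=|\tau_1|+|\tau_2| \qquad\text{and}\qquad \varphi(\tau)=\sum\nolimits_{k=0}^2 |\tau^\perp\cdot e^{ik\pi/3}|,
\]
which correspond to the square and the triangular lattice. In both cases the crystallographic directions are the directions of the bonds. We write $\varphi'(\tau;a)$ for the one-sided directional derivative of $\varphi$ and $\partial\varphi$ for its subdifferential.

For a rectifiable set $\Gamma$ with unit tangent $\tau$, we set $\Le(\Gamma):=\int_\Gamma\varphi(\tau)\dd\Hm$. An oriented rectifiable arc is \emph{monotone} if its tangent lies almost everywhere in one sector. Such an arc is a Lipschitz graph over the bisector of the sector, and $\Le(\Gamma)$ depends only on its endpoints.

\subsection*{Local minimizers}
Let $\Omega\subset\R^2$ be open. For $u\in SBV_{\rm loc}(\Omega)$, see \cite{AFP}, and a Borel set $A\subset\Omega$ we define
\[
E(u;A):=\int_A|\nabla u|^2\dd x+\Le(J_u\cap A).
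\]

\begin{definition}
A function $u\in SBV_{\rm loc}(\Omega)$ is a \emph{local minimizer} if $E(u;A)<\infty$ and $E(u;A)\le E(u';A)$ for all open sets $A\Subset\Omega$ and all $u'\in SBV_{\rm loc}(\Omega)$ with $\{u\ne u'\}\Subset A$. Its \emph{crack set} $K$ is the support in $\Omega$ of the measure $\Hm\llcorner J_u$.
\end{definition}

This includes the solutions of Dirichlet problems for \eqref{eq:intro}. We measure the elastic energy near a point by the scale invariant quantity
\[
\omega(x,r):=\frac1r\int_{B_r(x)}|\nabla u|^2\dd x .
\]

\subsection{Main result: Cleavage along crystallographic lines}

\begin{theorem}[Structure of crystalline cracks]\label{th:main}
Let $\varphi$ be a crystalline norm, and let $u$ be a local minimizer with crack set $K$.
\begin{itemize}
\item[(i)] \emph{Network:} Every $x\in K$ has a neighborhood in which $K$ coincides with the union of a finite number $N(x)\ge1$ of monotone arcs which start at $x$ and are otherwise disjoint.
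\item[(ii)] \emph{Cleavage:} There is a set $S\subset K$ without accumulation points in $\Omega$ such that every $x\in K\setminus S$ has a neighborhood $U$ with the following property. Either $\nabla u=0$ a.e.\ in $U$, or $K\cap U$ consists of one or two crystallographic segments.
\item[(iii)] \emph{Tips:} If $N(x)=1$, then $(K-x)/r$ converges locally in the Hausdorff distance, as $r\to0$, to a half-line $\{-te\colon t\ge0\}$. The unit vector $e$ is crystallographic, and
\[
\lim_{r\to0}\omega(x,r)=\varphi(e),\qquad \varphi'(e;e^\perp)\ge0,\qquad\varphi'(e;-e^\perp)\ge0 .
\]
If both inequalities are strict, then $K$ is a segment near $x$.
\end{itemize}
\end{theorem}

If $\Omega\setminus K$ is connected and $K\neq\emptyset$, then $u$ is a nonconstant harmonic function in $\Omega\setminus K$, and the first alternative in (ii) never occurs. This gives the following.

\begin{corollary}
If $\Omega\setminus K$ is connected, then $K\setminus S$ is, locally in $\Omega\setminus S$, a finite union of crystallographic segments.
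\end{corollary}

\begin{remark}
(i) The first alternative in Theorem \ref{th:main}(ii) cannot be omitted. Suppose that $\varphi(\tau)=\tau_1$ on a sector, which can be arranged by a rotation and a scaling. Let $\Gamma$ be any arc with tangent in this sector which joins the lateral sides of $\Omega=(0,1)\times(-H,H)$. Let $u=m$ above and $u=0$ below $\Gamma$, where $m^2\ge2H$. On almost every vertical line, a competitor either jumps or has Dirichlet energy at least $1$. Since $\varphi(\tau)\ge|\tau_1|$ for all $\tau$, its energy is at least $1=\Le(\Gamma)$. Thus $u$ is a local minimizer.

(ii) If the unit ball of $\varphi$ is a regular polygon, the inequalities in Theorem \ref{th:main}(iii) are strict by symmetry. Hence, for the square and the triangular lattice, every crack ends with a straight segment in a bond direction.

(iii) The set $S$ consists of the tips, the branch points, and the points where the gradient vanishes on one side of the crack in the sense of Definition \ref{def:deg}.

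(iv) By a linear change of variables, (i) and (ii) of the theorem extend to every positive definite quadratic elastic energy.
\end{remark}

The proof occupies the rest of the paper. Sections \ref{sec:prel} and \ref{sec:structure} reduce it to a statement on a single monotone arc, Theorem \ref{th:facet}, which is proved in Section \ref{sec:facet}.

\section{Preliminaries}\label{sec:prel}

\subsection{Density bounds and harmonic conjugates}
Since $\varphi$ is comparable to the Euclidean norm, a multiple of $u$ is a quasiminimizer of the Mumford--Shah functional. By \cite{BL}, see also \cite{DCL, FF}, this implies $\Hm(K\setminus J_u)=0$ and a lower density bound at small scales. An upper bound follows by cutting out a disc. As Theorem \ref{th:main} is local, we may thus assume that $\Omega$ is a disc and that
\begin{equation}\label{eq:dens}
E(u;B_r(x))\le C_0r\quad\text{if } B_r(x)\subset\Omega,\qquad \Hm(K\cap B_r(x))\ge c_0r\quad\text{if in addition } x\in K .
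\end{equation}
In the following, $c$ and $C$ denote positive constants which may change from line to line.

Let $K'$ be relatively closed in $\Omega$ with $\Hm(K')<\infty$, and let $u'\in H^1_{\rm loc}(\Omega\setminus K')$ satisfy $\nabla u'\in L^2$ and $\{u'\neq u\}\Subset\Omega$. The truncations of $u'$ lie in $SBV_{\rm loc}$ by \cite[Proposition 4.4]{AFP}. As $u$ is bounded on almost every circle, we can truncate $u'$ inside such a circle. Hence we may use $u'$ as a competitor. In particular, $u$ satisfies the hypothesis of the following known result \cite[Theorem 4.2]{DT}.

\begin{lemma}\label{lem:conj}
Let $B$ be a disc and let $K\subset B$ be relatively closed with $\Hm(K)<\infty$. Let $u\in H^1_{\rm loc}(B\setminus K)$ satisfy $\nabla u\in L^2(B;\R^2)$ and $\int\nabla u\cdot\nabla\psi=0$ for all $\psi\in H^1(B\setminus K)$ which vanish near $\partial B$. Then there is $v\in H^1(B)$ with $\nabla v=(\nabla u)^\perp$, and $v$ is quasi-everywhere constant on each continuum contained in $K$.
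\end{lemma}

For our minimizer, $v$ is continuous by \eqref{eq:dens} and Morrey's lemma, and thus it is constant on each continuum in $K$. The function $F:=u+iv$ is holomorphic outside $K$, with $F'=\partial_1u-i\partial_2u$. We also recall the monotonicity formula from \cite{Bon}.

\begin{lemma}\label{lem:bonnet}
Let $v\in H^1(B_R)$ be continuous, equal to zero on a closed set $K$, and harmonic in $B_R\setminus K$. Suppose that, for all $r<R$, the circle $\partial B_r$ meets $K$ and the components of $\partial B_r\setminus K$ have angle at most $\beta\le2\pi$. Then $r\mapsto r^{-2\pi/\beta}\int_{B_r}|\nabla v|^2$ is nondecreasing. If $\beta=2\pi$ and this function is a positive constant, then up to a rotation $v(re^{it})=Ar^{1/2}\cos(t/2)$ for $|t|\le\pi$, with $A\ne0$.
\end{lemma}

\begin{proof}
For a.e.\ $r$, an integration by parts and Wirtinger's inequality on each arc give
\[
\int_{B_r}|\nabla v|^2=\int_{\partial B_r}v\,\partial_rv\le\frac{\beta r}{\pi}\|\partial_\tau v\|_{L^2(\partial B_r)}\|\partial_rv\|_{L^2(\partial B_r)}\le\frac{\beta r}{2\pi}\int_{\partial B_r}|\nabla v|^2 .
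\]
If $\beta=2\pi$, equality forces $v$ to be a first eigenfunction of an arc of angle $2\pi$, and $r\partial_rv=v/2$.
\end{proof}

\subsection{Inner variations}
Let $X$ be a Lipschitz vector field and let $\psi\in H^1(\Omega\setminus K)$, both with compact support in $\Omega$. We set $\Phi_t={\rm id}+tX$ and compare $u$ with $(u+t\psi)\circ\Phi_t^{-1}$. For $\psi=0$ and $t\searrow0$ we obtain
\begin{equation}\label{eq:first}
\I(X)+\int_K\varphi'(\tau;\partial_\tau X)\dd\Hm\ge0,
\end{equation}
where
\[
\I(X):=\int\big(|\nabla u|^2\operatorname{div}X-2\nabla u\cdot DX\nabla u\big)\dd x=-2\re\int (F')^2\,\bar\partial X\dd x .
\]

Next, let $X=fe$ for a real function $f$ and a unit vector $e$. Write $p=\partial_eu$ and $q=\partial_{e^\perp}u$. In coordinates with $e=(1,0)$, the elastic energy of the competitor is the integral of the quadratic form
\[
(\xi_1,\xi_2)\mapsto\frac{1+t^2(\partial_2f)^2}{1+t\partial_1f}\,\xi_1^2-2t\,\partial_2f\,\xi_1\xi_2+(1+t\partial_1f)\,\xi_2^2,
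\]
evaluated at $\nabla u+t\nabla\psi$. If the deformation \emph{does not change the surface energy} for small $|t|$, the coefficient of $t^2$ must be nonnegative. This reads
\begin{equation}\label{eq:second}
\Q(f,\psi):=\int\big(p^2|\nabla f|^2+2Z\cdot\nabla\psi+|\nabla\psi|^2\big)\dd x\ge0,\qquad Z:=-p\nabla f+q(\nabla f)^\perp .
\end{equation}

\subsection{Compactness of blow-up sequences}
A \emph{blow-up sequence} is a sequence $(x_n,r_n)$ with $x_n\to x\in\Omega$ and $r_n\to0$. We associate with it
\[
u_n(z):=r_n^{-1/2}u(x_n+r_nz),\qquad K_n:=(K-x_n)/r_n .
\]
The jumps of $u_n$ may diverge, and we record this by labels. A \emph{configuration} is a triple $(\Sigma,w,\ell)$, where $\Sigma\subset\R^2$ is closed with locally finite $\Hm$-measure, $w\in H^1_{\rm loc}(\R^2\setminus\Sigma)$ satisfies $\nabla w\in L^2_{\rm loc}(\R^2;\R^2)$, and $\ell\colon\R^2\setminus\Sigma\to\mathbb N$ is locally constant. The components of $\R^2\setminus\Sigma$ are called \emph{regions}. The functions $\arctan w$ and $\mathbf 1_{\{\ell=k\}}$ lie in $SBV_{\rm loc}(\R^2)$. We denote the union of their jump sets by $J(w,\ell)\subset\Sigma$, and we set
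\[
E(w,\ell;A):=\int_A|\nabla w|^2\dd x+\Le(J(w,\ell)\cap A).
\]
The following is an anisotropic version of the compactness theorem in \cite{Bon, DLF}.

\begin{proposition}[Compactness]\label{prop:comp}
For every blow-up sequence there are a subsequence, a configuration $(\Sigma,w,\ell)$, and constants $c_n^k$ such that:
\begin{itemize}
\item[(a)] $K_n\to\Sigma$ locally in the Hausdorff distance, $u_n-c_n^\ell\to w$ locally uniformly in $\R^2\setminus\Sigma$, and $|c_n^k-c_n^l|\to\infty$ for distinct values $k,l$ of $\ell$.
\item[(b)] $\nabla u_n\to\nabla w$ in $L^2_{\rm loc}(\R^2;\R^2)$, $\Le\llcorner K_n\to\Le\llcorner\Sigma$ as Radon measures, and $\Hm(\Sigma\setminus J(w,\ell))=0$.
\item[(c)] $E(w,\ell;B_R)\le E(w',\ell';B_R)$ for every configuration $(\Sigma',w',\ell')$ which coincides with $(\Sigma,w,\ell)$ outside a compact subset of $B_R$.
\end{itemize}
\end{proposition}

\begin{proof}
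\emph{Step 1: Construction.} Along a subsequence, $K_n\to\Sigma$, and the measures $|\nabla u_n|^2\dd x$ and $\Le\llcorner K_n$ converge to some $\lambda$ and $\mu$. By \eqref{eq:dens} we have $\mu(\overline{B_r(y)})\ge cr$ for $y\in\Sigma$. Hence $\Sigma$ has locally finite $\Hm$-measure. Choose a point $y_j$ in each region. We may assume that the harmonic functions $u_n-u_n(y_j)$ converge locally smoothly in this region, and that all differences $u_n(y_i)-u_n(y_j)$ converge in $[-\infty,\infty]$. We give two regions the same label if and only if this limit is finite, and we let $c_n^k=u_n(y_j)$ for one fixed region with label $k$. This defines $w$ and $\ell$, and (a) holds. For labels which do not occur, we set $c^k_n=0$.

\emph{Step 2: Lower bound.} By Fatou's lemma, $\lambda\ge|\nabla w|^2\dd x$. For each $k$, the functions $\arctan(u_n-c_n^k)$ converge a.e.\ to a function $W_k$ which equals $\arctan w$ on $\{\ell=k\}$ and $\pm\pi/2$ elsewhere. Ambrosio's lower semicontinuity theorem \cite[Theorem 5.22]{AFP} gives $\mu\ge\Le\llcorner J_{W_k}$. Almost every line in a given direction meets $\Sigma$ in a locally finite set, so the traces of $w$ are finite $\Hm$-a.e. Therefore the sets $J_{W_k}$ cover $\Hm$-almost all of $J(w,\ell)$, and $\mu\ge\Le\llcorner J(w,\ell)$.

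\emph{Step 3: Upper bound.} Let $(\Sigma',w',\ell')$ be as in (c). We may assume that $\Sigma\cap\partial B_R$ is finite and $(\lambda+\mu)(\partial B_R)=0$, since this holds for a.e.\ $R$. Let $D$ be the union of the discs of radius $\eps$ centered at the points of $\Sigma\cap\partial B_R$. For small $\sigma$, the compact set $\overline{B_R}\setminus(B_{R-\sigma}\cup D)$ does not meet $\Sigma$. We define a competitor which is $0$ in $D$, equals $u_n$ outside $B_R\cup D$, and equals $w'+c_n^{\ell'}$ in $B_{R-\sigma}\setminus D$. In the remaining set we interpolate between $u_n$ and $w+c_n^\ell$ by a cut-off function. Inside $B_R\setminus\overline D$, the truncations of this function jump only on $J(w',\ell')$, up to a null set. Letting $n\to\infty$ and then $\eps\to0$, minimality yields
\[
(\lambda+\mu)(B_R)\le E(w',\ell';B_R).
\]

\emph{Step 4: Conclusion.} The choice $(w',\ell')=(w,\ell)$ shows that both inequalities of Step 2 are equalities. This gives (c) and the strong convergence of the gradients. Finally, $\mu=\Le\llcorner J(w,\ell)$ has density zero at $\Hm$-a.e.\ point outside $J(w,\ell)$, but positive lower density at every point of $\Sigma$.
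\end{proof}

We call $(\Sigma,w,\ell)$ a \emph{blow-up limit}, and we say that it is \emph{unstressed} if $\nabla w=0$. By (b) and (c), blow-up limits satisfy \eqref{eq:dens}--\eqref{eq:second}, possibly with a smaller $c_0$, and Lemma \ref{lem:conj} applies to them. We write $\omega_w$, $v$, and $F=w+iv$ for the corresponding objects. By a diagonal argument, any sequence of translations and dilations of $(\Sigma,\nabla w)$ has a subsequence which converges to another blow-up limit.

\section{Structure of the crack set: Proof of Theorem \ref{th:main}}\label{sec:structure}

In Subsection \ref{sec:limits} we classify the blow-up limits. In Subsection \ref{sec:top} we deduce that $K$ is a locally finite graph, and in Subsection \ref{sec:proof} we prove the main result.

\subsection{Classification of blow-up limits}\label{sec:limits}

The idea of the next proof, namely to add the second variations for two perpendicular translations and to use the Hodge decomposition, is due to {\sc Deangelis} \cite{Dea}. We give the details since we have to allow for an anisotropy and for several regions.

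\begin{lemma}\label{lem:unbounded}
For every blow-up limit, all connected components of $\Sigma$ are unbounded.
\end{lemma}

\begin{proof}
Suppose first that $\Sigma$ is compact and nonempty. By \eqref{eq:dens}, the Laurent expansion of $F$ at infinity has the form $b+O(|z|^{-1})$. We replace $w$ by $\re b$ in $B_R$, interpolate in $B_{2R}\setminus B_R$, and take $\ell$ constant. This removes $\Sigma$ at a cost $O(R^{-2})$, a contradiction.

Now suppose that $\Sigma$ is unbounded and has a bounded component. This component lies in a compact, relatively open subset of $\Sigma$. Hence there are smooth Jordan domains $U\Subset U'$ such that $\Sigma$ meets $U$ but not $\overline{U'}\setminus U$. Let $\chi\in C_c^\infty(U')$ be equal to $1$ on $\overline U$. The fields $X=\chi$ and $X=i\chi$ translate $\Sigma\cap U$ and fix the rest of $\Sigma$, so \eqref{eq:second} applies to both. The corresponding fields are $Z=-2F'\bar\partial\chi$ and $Z^\perp$. Adding the two inequalities, we get
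\begin{equation}\label{eq:sum}
\int\big(|Z|^2+2Z\cdot\nabla\psi_1+2Z^\perp\cdot\nabla\psi_2+|\nabla\psi_1|^2+|\nabla\psi_2|^2\big)\dd x\ge0 .
\end{equation}
Let $\Psi=\Psi_1-i\Psi_2$ be the Cauchy transform of $F'\bar\partial\chi$. It is smooth, $\Psi=O(|z|^{-1})$, and $\bar\partial\Psi=F'\bar\partial\chi$. Equivalently,
\[
Z=-\nabla\Psi_1+(\nabla\Psi_2)^\perp,\qquad Z^\perp=-\nabla\Psi_2-(\nabla\Psi_1)^\perp .
\]
In view of the decay, $\psi_j=\Psi_j$ is admissible in \eqref{eq:sum} by approximation, and for this choice the integral vanishes. Hence its first variation in $\psi_1$ and $\psi_2$ vanishes as well, i.e.,
\[
\int(\nabla\Psi_j)^\perp\cdot\nabla h\dd x=0\qquad\text{for $j=1,2$ and all $h\in H^1(\R^2\setminus\Sigma)$ with compact support.}
\]
We take $h=\eta W$ with $\eta\in C_c^\infty$, where $W$ is $\arctan w$ or $\mathbf 1_{\{\ell=k\}}$. Since $(\nabla\Psi_j)^\perp$ is smooth and divergence free, we obtain $\partial_\tau\Psi_j=0$ a.e.\ on $J_W$, and thus a.e.\ on $\Sigma$.

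The function $\Psi$ is holomorphic in $U$ and in $\C\setminus\overline{U'}$, and $\Sigma$ has positive length in both domains. Therefore, $\Psi$ is constant in $U$ and zero outside $U'$. The function $\chi F'-\Psi$ is holomorphic in a connected neighborhood of $\C\setminus U$ and vanishes outside $U'$. So it vanishes identically, and $F'$ is constant near $\partial U$. Let $w_0+iv_0$ be the affine function which agrees with $F$ near $\partial U$. As $v\in H^1(U)$, Dirichlet's principle gives
\[
\int_U|\nabla w_0|^2=\int_U|\nabla v_0|^2\le\int_U|\nabla v|^2=\int_U|\nabla w|^2 .
\]
Replacing $w$ by $w_0$ and $\ell$ by a constant in $U$, we remove $\Sigma\cap U$ at no cost, a contradiction.
\end{proof}

Consider the sets
\[
\mathcal E:=\{e\colon|e|=1,\ \varphi(e)e\in\partial\varphi(e)\},\qquad\Lambda:=\varphi(\mathcal E).
\]
Both are finite, as the interior of each sector contains at most one element of $\mathcal E$. A \emph{crack tip with direction} $e\in\mathcal E$ is a configuration with $\Sigma=\{-te\colon t\ge0\}$ and $F=\pm i\sqrt{2\varphi(e)z/(\pi e)}+{\rm const}$. Here $\omega_w(0,\cdot)\equiv\varphi(e)$.

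\begin{lemma}\label{lem:dich}
Let $(\Sigma,w,\ell)$ be a blow-up limit.
\begin{itemize}
\item[(a)] For $y\in\Sigma$, the function $\omega_w(y,\cdot)$ is nondecreasing.
\item[(b)] If $0\in\Sigma$ and $\omega_w(0,\cdot)$ is a positive constant, then the limit is a crack tip with a direction $e\in\mathcal E$, and $\I(X)=-\varphi(e)\,e\cdot X(0)$ for all Lipschitz fields $X$ with compact support.
\item[(c)] If the limit is not unstressed, then $\lim_{R\to\infty}\omega_w(0,R)\in\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that $v$ is constant on $\Sigma$. Let $y,y'\in\Sigma\cap B_{R_0}$, let $\sigma=[y,y']$, and let $R>2R_0$. Denote by $\Pi$ the orthogonal projection in $L^2(B_R;\R^2)$ onto the closure of the gradients of those $\psi\in H^1(B_R\setminus(\Sigma\cup\sigma))$ which vanish near $\partial B_R$. Minimality gives $\|\Pi\nabla w\|_{L^2}^2\le\Le(\sigma)$. Lemma \ref{lem:conj} applies to the gradient field $\nabla w-\Pi\nabla w$ and the set $\Sigma\cup\sigma$, and yields a conjugate $v'$. By Lemma \ref{lem:unbounded}, there are continua in $\Sigma\cap\overline{B_{R/2}}$ which join $y$ and $y'$ to $\partial B_{R/2}$. On each of them $v$ is constant, and $v'$ is quasi-everywhere constant on their union with $\sigma$. Hence $v-v'$ oscillates by at least $|v(y)-v(y')|$ on a.e.\ circle $\partial B_r$ with $R_0<r<R/2$, and
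\[
\frac{|v(y)-v(y')|^2}{2\pi}\log\frac R{2R_0}\le\int_{B_R}|\nabla(v-v')|^2=\|\Pi\nabla w\|^2_{L^2}\le\Le(\sigma).
\]
Letting $R\to\infty$, we get $v(y)=v(y')$. We normalize $v=0$ on $\Sigma$.

Now (a) follows from Lemmas \ref{lem:bonnet} and \ref{lem:unbounded}. In the situation of (b), Lemma \ref{lem:bonnet} gives $F=iA\sqrt{z/e}+{\rm const}$ for a unit vector $e$ and a real $A\neq0$. The set $\Sigma$ lies in $\{v=0\}$ and $v$ is harmonic outside $\Sigma$, so $\Sigma=\{-te\colon t\ge0\}$. From $(F')^2=-A^2/(4ez)$ and $\bar\partial(1/z)=\pi\delta_0$ we compute $\I(X)=-\gamma\,e\cdot X(0)$, where $\gamma=\pi A^2/2=\omega_w(0,1)$. We insert $X=\chi a$ in \eqref{eq:first}, with $a\in\R^2$ and a radially decreasing cut-off function with $\chi(0)=1$. This gives $\varphi'(e;a)\ge\gamma\,e\cdot a$ for all $a$, i.e., $\gamma e\in\partial\varphi(e)$. Hence $\gamma=\varphi(e)$ and $e\in\mathcal E$.

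For (c), note that $\Sigma\ne\emptyset$, since otherwise $w$ is constant by \eqref{eq:dens} and Liouville's theorem. For $y\in\Sigma$, the limit of $\omega_w(y,R)$ as $R\to\infty$ exists by (a), and it is positive. It is also the limit of $\omega_w(0,R)$. We conclude by applying (b) to a limit of the rescalings of $(\Sigma,\nabla w)$ around $y$ at scales $R\to\infty$.
\end{proof}

We define the set of \emph{tips} by $T:=\{x\in\Omega\colon\liminf_{r\to0}\omega(x,r)>0\}\subset K$.

\begin{proposition}[Classification]\label{prop:class}
The set $T$ has no accumulation point in $\Omega$. For $x\in T$, every limit along a sequence $(x,r_n)$ is a crack tip. If $\dist(x_n,T)/r_n\to\infty$, every limit along $(x_n,r_n)$ is unstressed. In particular, each blow-up limit is unstressed or a translate of a crack tip.
\end{proposition}

\begin{proof}
\emph{Step 1: Propagation of smallness.} Let $\eps_0=\frac12\min_{|e|=1}\varphi(e)$. We claim that for each compact $\Omega'\subset\Omega$ there is $\eps_1>0$ such that
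\begin{equation}\label{eq:small}
x\in\Omega',\ r\le\eps_1,\ \omega(x,r)\le\eps_1\quad\Longrightarrow\quad\omega(y,s)\le\eps_0\ \text{ for all } y\in B_{r/2}(x),\ s\le r/2 .
\end{equation}
Otherwise there are $x_n\in\Omega'$, $r_n\to0$, and $y_n\in B_{r_n/2}(x_n)$ such that $\omega(x_n,r_n)\to0$, while $\omega(y_n,s_n)=\eps_0$ for some $s_n\le r_n/2$. We choose the largest such $s_n$, so that $\omega(y_n,\cdot)\le\eps_0$ on $[s_n,r_n/2]$. As $\eps_0s_n\le r_n\omega(x_n,r_n)$, we have $r_n/s_n\to\infty$. A limit along $(y_n,s_n)$ satisfies $\omega_w(0,1)=\eps_0$ and $\omega_w(0,R)\le\eps_0$ for $R\ge1$. This contradicts Lemma \ref{lem:dich}(c).

By the same lemma, a limit with $\omega_w(0,\cdot)\le\eps_0$ is unstressed. Hence, under the assumptions of \eqref{eq:small}, the disc $B_{r/2}(x)$ does not meet $T$. It also follows that $T$ is closed, and that all limits along sequences with $x_n\to x\notin T$ are unstressed.

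\emph{Step 2: Limits at a tip.} Let $x\in T$. Suppose that $\omega(x,r)$ has no limit as $r\to0$, and choose $\gamma\notin\Lambda$ strictly between its lower and upper limits. Let $\rho_n\to0$ realize the lower limit, and let $r_n$ be the largest radius below $\rho_n$ with $\omega(x,r_n)=\gamma$. A limit along $(x,r_n)$ satisfies $\omega_w(0,R)\ge\omega_w(0,1)=\gamma$ for $R\ge1$, by Lemma \ref{lem:dich}(a). This forces $\rho_n/r_n\to\infty$. But then $\omega_w(0,R)=\gamma$ for all $R\ge1$, contrary to Lemma \ref{lem:dich}(c). So $\omega(x,r)$ has a positive limit, and all limits along sequences $(x,r_n)$ are crack tips by Lemma \ref{lem:dich}(b).

\emph{Step 3: Points near a tip.} Let $x\in T$ and $x_n\to x$ with $d_n=|x_n-x|>0$. A crack tip has bounded gradient away from the origin. By Step 2, there is thus $\sigma>0$ such that $\omega(x_n,\sigma d_n)\le\eps_1$ for large $n$. Now \eqref{eq:small} shows that $x_n\notin T$, and that every limit along $(x_n,r_n)$ with $r_n/d_n\to0$ is unstressed. If instead $d_n/r_n$ stays bounded, the limits are translates of those in Step 2.
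\end{proof}

Unstressed limits need not be cones, but the following properties will suffice.

\begin{lemma}\label{lem:unstressed}
An unstressed blow-up limit has finitely many regions, and each of them contains arbitrarily large discs. In particular, $\Sigma$ contains no Jordan curve. Moreover, $\Hm$-a.e.\ point of $\Sigma$ lies in the reduced boundary of one of the sets $\{\ell=k\}$.
\end{lemma}

\begin{proof}
The function $w$ is constant on each region, and the regions form a Caccioppoli partition. Thus the reduced boundary $\partial^*G$ of a region $G$ is covered, up to a null set, by the reduced boundaries of the other regions \cite[Theorem 4.17]{AFP}. No region $G$ is bounded. Otherwise we could give it the value and the label of a region $G'$ with $\Hm(\partial^*G\cap\partial^*G')>0$, and this would lower the energy. By \eqref{eq:dens}, there are arbitrarily large circles which meet $\Sigma$ in at most $C$ points. Hence the number of regions is finite.

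Suppose that a region $G$ contains no disc of radius $L$. Then $G$ lies in the $L$-neighborhood of $\Sigma$, and \eqref{eq:dens} gives $|G\cap B_R|\le CR$ for large $R$. Consequently, there are arbitrarily large $R$ with $\Hm(G\cap\partial B_R)\le C$. Moreover, the set of radii $r<R$ for which $G$ has full measure in $\partial B_r$ has measure at most $C\sqrt R$. Since $G$ meets all large circles, slicing gives $\Hm(\partial^*G\cap B_R)\ge R/2$ for large $R$. Some region $G'$ shares a fixed fraction of this boundary. Giving $G\cap B_R$ the value and the label of $G'$ saves $cR$ and costs $C$, a contradiction.

Finally, $w$ is bounded. We replace it by $\chi w$, where $\chi$ vanishes in $B_{\sqrt R}$ and increases logarithmically to $1$ on $\partial B_R$. This costs $C/\log R$ and removes all jumps in $B_{\sqrt R}$ across which $\ell$ does not change. Letting $R\to\infty$, we obtain the last assertion.
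\end{proof}

\subsection{Topology of the crack set}\label{sec:top}

We now transfer these properties to $K$. We fix a compact set $\Omega'\subset\Omega$, on which the constants may depend, and we enlarge it when needed without further notice.

\begin{lemma}\label{lem:john}
There are $M\ge1$ and $r_1>0$ such that the following holds.
\begin{itemize}
\item[(a)] Each $y\in\Omega'\setminus K$ with $d=\dist(y,K)\le r_1$ can be joined to a point $y'$ with $\dist(y',K)=2d$ by a path of length at most $Md$ whose distance from $K$ is at least $d/M$.
\item[(b)] No Jordan curve in $K$ of diameter at most $r_1$ meets $\Omega'$.
\item[(c)] If an arc in $K$ of diameter at most $r_1$ meets $\Omega'$, then its length is at most $M$ times the distance between its endpoints.
\end{itemize}
\end{lemma}

\begin{proof}
If (a) fails for $M=n$ at points $y_n$ with $d_n\to0$, we take a limit along $(y_n,d_n)$. By Proposition \ref{prop:class} and Lemma \ref{lem:unstressed}, the region containing the origin contains a disc of radius $3$. A path from the origin to its center provides the required path for large $n$, a contradiction. Property (b) follows by iterating (a) from a point inside the curve.

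If (c) fails, we find arcs of diameter $r_n\to0$ for which the ratio of length and distance of the endpoints diverges. Their length is at most $Cr_n$ by \eqref{eq:dens}. After a blow-up at scale $r_n$, their constant speed parametrizations $\gamma_n$ converge uniformly to a nonconstant closed Lipschitz curve $\gamma$ in $\Sigma$. For $h\in C_c(\R^2)$ with $h\ge0$, lower semicontinuity and Proposition \ref{prop:comp}(b) give
\[
\int h(\gamma)\varphi(\dot\gamma)\dd t\le\liminf_{n\to\infty}\int h(\gamma_n)\varphi(\dot\gamma_n)\dd t\le\int_\Sigma h\,\varphi(\tau)\dd\Hm .
\]
By the area formula, $\gamma$ covers $\Hm$-a.e.\ point at most once. On the other hand, $\Sigma$ contains no Jordan curve. So two distinct points of $\gamma$ are joined by only one arc in $\Sigma$, and $\gamma$ covers this arc twice. This is a contradiction.
\end{proof}

A compact set $D\subset K$ is called \emph{pendant} if it has at most one point in common with $\overline{K\setminus D}$. Examples are isolated pieces of $K$ and dangling branches. Let $c_1=\min\{1,c_0/3\}$.

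\begin{lemma}\label{lem:pendant}
There is $\eta\in(0,1)$ with the following property. For $y\in\Omega'\setminus T$ and
\[
\delta(y):=\eta\min\{1,\dist(y,T)\},
\]
the disc $B_{\delta(y)}(y)$ contains no pendant set $D$ with $\Hm(D)\ge c_1\diam D>0$.
\end{lemma}

\begin{proof}
Otherwise we find such sets $D_n$ with $\eta=1/n$. We blow up at a point of $D_n$ at scale $\diam D_n$, and we keep the notation $D_n$ for the rescaled sets. Then $D_n\subset\overline{B_1}$ and $\Hm(D_n)\ge c_1$. The limit is unstressed by Proposition \ref{prop:class}. Fix $R>2$ with $\Hm(\Sigma\cap\partial B_R)=0$.

Let $z\in B_R\setminus K_n$. Iterating Lemma \ref{lem:john}(a), we join $z$ to a point $z'\in B_{R+2M}$ with $\dist(z',K_n)\ge1$. By \eqref{eq:dens} and harmonicity we have $|\nabla u_n|\le C\dist(\cdot,K_n)^{-1/2}$. Summing a geometric series along the path, we get $|u_n(z)-u_n(z')|\le C$. For large $n$, the point $z'$ lies in a fixed compact subset of $\R^2\setminus\Sigma$. Hence, by Proposition \ref{prop:comp}(a), there is exactly one label $k$ with $|u_n(z)-c_n^k|\le C$, for a suitable constant $C$. As $u_n$ is continuous outside $K_n$, this label is locally constant. We have thus divided $B_R\setminus K_n$ into finitely many open sets $E_n^k$, which converge in measure to the sets $\{\ell=k\}\cap B_R$.

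Let $S_n=B_R\cap\bigcup_k\partial^*E_n^k\subset K_n$. The lower semicontinuity of the anisotropic perimeter, Lemma \ref{lem:unstressed}, and Proposition \ref{prop:comp}(b) yield
\[
\liminf_{n\to\infty}\Le(S_n)=\liminf_{n\to\infty}\frac12\sum_k\Le(\partial^*E_n^k\cap B_R)\ge\Le(\Sigma\cap B_R)=\lim_{n\to\infty}\Le(K_n\cap B_R).
\]
Therefore $\Hm(D_n\setminus S_n)\to0$.

By \cite[Corollary 1]{ACMM}, the reduced boundary of $E_n^k$ is, up to a null set, a countable union of rectifiable Jordan curves. These curves lie in the closed set $K_n\cup\partial B_R$. A Jordan curve remains connected after removing one point, and $D_n$ is pendant. So if one of the curves meets $D_n$ in two points, it is contained in $D_n$. This is excluded by Lemma \ref{lem:john}(b). Hence $\Hm(D_n\cap S_n)=0$, which contradicts $\Hm(D_n)\ge c_1$.
\end{proof}

\begin{proposition}[The crack is a graph]\label{prop:graph}
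Near each $x\in K$, the set $K$ coincides with a union of $N(x)<\infty$ rectifiable arcs which start at $x$ and are otherwise disjoint. We have $N(x)=1$ if and only if $x\in T$. If $\eta$ is small enough and $x\in\Omega'\setminus T$, the arcs can be continued in $K$, without meeting each other, until they reach $\partial B_{\delta(x)/2}(x)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Points outside $T$.} We may assume that $2\eta\le r_1$. Choose $\rho\in(\delta(x)/2,\delta(x))$ such that $K\cap\partial B$ is finite, where $B=B_\rho(x)$. We claim that every component of $K\cap\overline B$ meets $\partial B$. If not, there is a nonempty compact set $D\subset B$ which is relatively open in $K$. Let $0<s<\dist(D,(K\setminus D)\cup\partial B)$. We replace $D$ by one of its equivalence classes with respect to finite chains with steps shorter than $s$. Then $D$ is pendant, and discs of radius $s$ centered in $D$ meet $K$ only in $D$. A chain between two points of $D$ at maximal distance contains the centers of more than $\diam D/(3s)$ disjoint discs of this kind. So $\Hm(D)\ge c_1\diam D>0$ by \eqref{eq:dens}, contrary to Lemma \ref{lem:pendant}.

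Thus $K\cap\overline B$ is a finite union of continua of finite length. These are arcwise and locally connected, and they contain no Jordan curve by Lemma \ref{lem:john}(b). Let $Y$ be the union of $K\cap\partial B$ and of all arcs in $K\cap\overline B$ with both endpoints on $\partial B$. It is a finite union of finite trees, whose leaves lie on $\partial B$. The closure of a component of $(K\cap B)\setminus Y$ meets $Y$ in exactly one point, as there are no Jordan curves. It would therefore be a nondegenerate pendant continuum, which is excluded by Lemma \ref{lem:pendant}. Hence $K\cap\overline B=Y$. This proves the assertions for $x\notin T$.

\emph{Step 2: Tips.} Let $x\in T$, and fix $\eps>0$ much smaller than $\eta/M$. By Proposition \ref{prop:class}, there is $r>0$ such that, for all $s\le r$, the set $K\cap B_{2s}(x)$ lies within distance $\eps s$ of a half-line starting at $x$. We may also assume that $\delta(y)=\eta|y-x|$ in $B_r(x)\setminus\{x\}$.

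Let $y\in K$ with $0<d=|y-x|<r$. Each of the $N(y)\ge2$ arcs from Step 1 reaches $\partial B_{\eta d/2}(y)$ within distance $C\eps d$ of one of two points on the half-line. By Lemma \ref{lem:john}(c), no two arcs arrive near the same point. Hence $N(y)=2$, and one of the arcs ends at distance at most $(1-\eta/4)d$ from $x$. By iteration, every $y\in K\cap B_{r/2}(x)\setminus\{x\}$ is joined to $x$ by an arc in $K\cap B_r(x)$.

As there are neither branch points in $B_r(x)\setminus\{x\}$ nor small Jordan curves, two such arcs are nested or meet only at $x$. The latter contradicts Lemma \ref{lem:john}(c), since they would cross a small circle $\partial B_s(x)$ at points of distance at most $C\eps s$. Fix one of these arcs. By Lemma \ref{lem:john}(c), the arcs belonging to points sufficiently close to $x$ are shorter, and thus contained in it. So $K$ coincides with this arc near $x$.
\end{proof}

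\subsection{Proof of the main result}\label{sec:proof}

It remains to formulate the faceting result. Let $\Hp$ be the upper half-plane. Suppose that, near a point $y$, the crack is a monotone arc $\Gamma$ which has $y$ in its interior. Let $g$ map $B_1\cap\Hp$ conformally onto a one-sided neighborhood of $y$, such that $(-1,1)$ is mapped into $\Gamma$ and $g(0)=y$. Since $v$ is constant on $\Gamma$, the function $F\circ g$ extends holomorphically to $B_1$ by reflection.

\begin{definition}\label{def:deg}
The point $y$ is \emph{degenerate} if, for at least one of the two sides of $\Gamma$, the function $F\circ g$ is nonconstant and $(F\circ g)'(0)=0$.
\end{definition}

Again by reflection, this does not depend on the choice of $g$.

\begin{theorem}[Faceting]\label{th:facet}
Consider the local minimizer or one of its blow-up limits. Suppose that the crack coincides near $y$ with a monotone arc $\Gamma$ which has $y$ in its interior. Suppose also that $y$ is not degenerate, and that the gradient does not vanish identically near $y$. Then, near $y$, the arc $\Gamma$ consists of one or two crystallographic segments.
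\end{theorem}

We postpone the proof to Section \ref{sec:facet} and first complete the proof of the main result.

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $x\in K$. We work in a small neighborhood $U$ of $x$ in which $K$ is as in Proposition \ref{prop:graph}, and we normalize $v=0$ on $K\cap U$.

\emph{Step 1: Decay of the elastic energy.} Let $y\in K\setminus T$ be close to $x$, and let $\rho\le\delta(y)/2$. We decrease $\eta$ if necessary, so that $B_\rho(y)\subset U$. By Proposition \ref{prop:graph} and Lemma \ref{lem:john}(c), the circle $\partial B_\rho(y)$ contains two points of $K$ at distance at least $2\rho/M$. Thus Lemma \ref{lem:bonnet} applies with $\beta=2\pi-2/M$. For some $\alpha\in(0,1)$, we get
\begin{equation}\label{eq:decay}
\omega(y,\rho)\le C\big(\rho/\delta(y)\big)^\alpha .
\end{equation}

\emph{Step 2: The Cahn--Hoffman field.} We orient the arcs in $U$. The functional $Y\mapsto\int_{K\cap U}\varphi'(\tau;Y)\dd\Hm$ is sublinear and continuous on $L^1(K\cap U;\R^2)$. By \eqref{eq:first}, the number $-\I(X)$ depends only on $\partial_\tau X$ and is dominated by this functional. The Hahn--Banach theorem therefore yields $\xi\in L^\infty(K\cap U;\R^2)$ with
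\begin{equation}\label{eq:CH}
\xi\in\partial\varphi(\tau)\ \text{ a.e.},\qquad\int_K\xi\cdot\partial_\tau X\dd\Hm=-\I(X)
\end{equation}
for all Lipschitz fields $X$ with compact support in $U$.

Let $\gamma$ be the arclength parametrization of one of the arcs starting at $x$. If $N(x)=2$, we take instead the union of both arcs. We regard $\xi$ as a function of arclength. Let $I'\subset I$ be short intervals with $|I'|\ge|I|/2$, and let $y\in\gamma(I)$. Let $h$ be the primitive of $\mathbf 1_{I'}/|I'|-\mathbf 1_I/|I|$ which vanishes outside $I$. We view $h$ as a function on $K\cap U$ which is zero outside $\gamma(I)$. By Lemma \ref{lem:john}(c), it is Lipschitz with constant $C/|I|$ with respect to the Euclidean distance. We extend it to a function with the same property which is supported in $B_{2|I|}(y)$. Testing \eqref{eq:CH} with $X=ha$, $a\in\R^2$, we obtain
\begin{equation}\label{eq:camp}
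\Big|\fint_{I'}\xi-\fint_I\xi\Big|\le C\,\omega(y,2|I|).
\end{equation}
If $x\notin T$, then $\delta$ is bounded from below near $x$. So \eqref{eq:decay} and \eqref{eq:camp} show that $\xi$ is H\"older continuous along $\gamma$, up to the point $x$.

\emph{Step 3: Continuity of $\xi$ at a tip.} Let $x=\gamma(0)\in T$, and orient the arc towards $x$. Now $\delta(\gamma(s))\ge cs$. Hence \eqref{eq:decay} and \eqref{eq:camp} show that $\xi$ is continuous for $s>0$, and that the functions $\xi(r\,\cdot)$ are equicontinuous on $[1,2]$ for small $r$.

Let $r_n\to0$ be such that the limit along $(x,r_n)$ is a crack tip with direction $e$. Fix $1\le s_1<s_2\le2$. We test \eqref{eq:CH} with $X=h_na$, where $h_n$ is $1$ on $\gamma([0,s_1r_n])$, is $0$ beyond $\gamma(s_2r_n)$, and is affine in arclength in between. We extend $h_n$ as in Step 2. The rescaled fields are uniformly Lipschitz, have uniformly bounded supports, and take the value $a$ at the origin. By the strong convergence of the gradients and Lemma \ref{lem:dich}(b),
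\[
\fint_{s_1r_n}^{s_2r_n}\xi\cdot a\ \longrightarrow\ \varphi(e)\,e\cdot a .
\]
Consequently $\xi(r_n\,\cdot)\to\varphi(e)e$ uniformly on $[1,2]$. As $\mathcal E$ is finite and $\xi$ is continuous for $s>0$, the direction $e$ does not depend on the sequence, and $\xi(s)\to\varphi(e)e$ as $s\to0$.

\emph{Step 4: Proof of {\rm (i)}.} Let $\mathcal W=\partial\varphi(0)$ be the polygon dual to the unit ball of $\varphi$. The condition $\xi\in\partial\varphi(\tau)$ means that $\xi\in\partial\mathcal W$ and that $\tau$ lies in the normal cone to $\mathcal W$ at $\xi$. This cone is a sector if $\xi$ is a vertex, and a crystallographic ray otherwise. The normal cones at points near $\xi_0\in\partial\mathcal W$ are contained in the normal cone at $\xi_0$. Since $\xi$ is continuous up to $x$, the arc $\gamma$ is monotone near $x$. This proves (i). It also shows that $K$ is a single monotone arc near each point with $N=2$.

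\emph{Step 5: Proof of {\rm (ii)}.} Let $S$ consist of the points with $N\ne2$ and the degenerate points. In view of Theorem \ref{th:facet}, we only have to show that $S$ does not accumulate at $x$. All points of $K\setminus\{x\}$ near $x$ satisfy $N=2$. The arcs starting at $x$, stopped when they first leave a small disc around $x$, divide this disc into $N(x)$ simply connected domains. We map $\Hp$ conformally onto each of them. By Carath\'eodory's theorem, such a map $g$ is continuous up to the boundary, and we normalize $g(0)=x$. By reflection, $F\circ g$ extends holomorphically to a neighborhood of $0$. So it is constant, or its derivative has no zeros in a punctured neighborhood of $0$. These maps parametrize both sides of all points of $K\setminus\{x\}$ near $x$. Hence none of these points is degenerate.

\emph{Step 6: Proof of {\rm (iii)}.} If $N(x)=1$, then $x\in T$. By Step 3, all limits along sequences $(x,r_n)$ are crack tips with the same direction $e\in\mathcal E$. In particular, $\omega(x,r)\to\varphi(e)$. The point $-e$ of the limit is not degenerate, so $e$ is crystallographic by Theorem \ref{th:facet}. Thus $\partial\varphi(e)$ is an edge of $\mathcal W$ which contains $\varphi(e)e$, and
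\[
\varphi'(e;\pm e^\perp)=\max\{\pm\xi\cdot e^\perp\colon\xi\in\partial\varphi(e)\}\ge0 .
\]
If both inequalities are strict, then $\varphi(e)e$ lies in the relative interior of this edge. By Step 3, the same is true for $\xi(s)$ if $s$ is small, and then $\tau=e$ near $x$.
\end{proof}

\section{Proof of the faceting result}\label{sec:facet}

In this section we prove Theorem \ref{th:facet}. The only consequence of minimality that we use, apart from the properties of $v$, is the inequality \eqref{eq:second}. We denote the displacement by $u$ also in the case of a blow-up limit.

\subsection*{Conformal coordinates}
We may assume that $y=0$ and that the tangent of $\Gamma$ lies in the sector spanned by $1$ and $e^{i\theta}$, where $0<\theta<\pi$. Let $U$ be a disc around $0$ in which the crack coincides with $\Gamma$ and which does not contain the endpoints of $\Gamma$. We write points as $z=a+be^{i\theta}$ with $a,b\in\R$. Both coordinates are nondecreasing along $\Gamma$.

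We extend $\Gamma$ by two horizontal half-lines to a complete monotone curve, and we shrink $U$ so that it does not meet them. This curve is a graph over the bisector of the sector, with Lipschitz constant at most $\tan(\theta/2)$. Let $\Omega^+$ and $\Omega^-$ be the domains to its left and to its right. Then $-\Omega^-$ lies to the left of a curve of the same type. Let
\[
g_+\colon\Hp\to\Omega^+,\qquad g_-\colon\Hp\to-\Omega^-
\]
be conformal maps which fix $0$ and $\infty$. By \cite[Theorem 1.1]{Ken}, each $g=g_\pm$ extends to a homeomorphism of the closures which is locally absolutely continuous on $\R$. Its derivative on $\R$ is a.e.\ nonzero and equal to the nontangential limit of $g'$. Moreover,
\[
0\le\arg g'\le\theta\qquad\text{in }\Hp .
\]
Hence $(e^{i\theta/2}/g')^{\pi/\theta}$ has nonnegative real part. This has two classical consequences. First, $1/g'$ belongs locally to the Hardy space $H^r$ for $1<r<\pi/\theta$, so that $1/g'(\cdot+i\eps)$ converges in $L^1_{\rm loc}(\R)$ as $\eps\to0$. Secondly, Harnack's inequality gives
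\begin{equation}\label{eq:harnack}
|g'(\zeta)|^{-1}\ge c\,(\im\zeta)^{\theta/\pi}\qquad\text{for }\zeta\in B_1\cap\Hp .
\end{equation}
We consider the nonnegative harmonic functions
\[
h_0:=-\im\frac1{g'}=\frac{\sin(\arg g')}{|g'|},\qquad h_1:=\im\frac{e^{i\theta}}{g'}=\frac{\sin(\theta-\arg g')}{|g'|}.
\]
Note that $h_0>0$ at a.e.\ boundary point where the tangent is not horizontal.

\subsection*{Two auxiliary lemmas}
We can shear $\Gamma$ along either of the two crystallographic directions. The first lemma selects a direction which works for both sides of the crack at once.

\begin{lemma}[Choice of the direction]\label{lem:choice}
There is $j\in\{0,1\}$ such that $\int_{-1}^1h_j(s)s^{-2}\dd s=\infty$ both for $g=g_+$ and for $g=g_-$.
\end{lemma}

The reflection across the bisector exchanges the two directions, the two sides, and the functions $h_0$ and $h_1$. We may therefore assume that $j=0$, and we use \eqref{eq:second} with $e=1$. Let $\Q^\pm$ denote the part of the integral $\Q$ over $\Omega^\pm$. The second lemma contains the instability.

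\begin{lemma}[Instability on one side]\label{lem:inst}
Suppose that $u$ is not constant near $0$ in $\Omega^+$. Then there is $\rho>0$ with the following property. For every Lipschitz function $f$ with support in $B_\rho$ and $\int_\Gamma f^2\dd b>0$, there is $\psi\in H^1(\Omega^+)$, vanishing outside a compact subset of $U$, such that $\Q^+(f,\psi)<0$. The same holds for $\Omega^-$.
\end{lemma}

\subsection*{Proof of the faceting result}

\begin{proof}[Proof of Theorem \ref{th:facet}]
By assumption, $u$ is nonconstant near $0$ on at least one side. We choose $\rho$ such that $B_\rho\Subset U$ and such that Lemma \ref{lem:inst} holds on each side where $u$ is nonconstant. If $u$ is constant near $0$ on the other side, this side contributes nothing to $\Q$ for $\psi=0$ and small $\rho$.

Let $\Gamma'\subset\Gamma\cap B_{\rho/2}$ be an arc with $0$ in its interior, and let $[a_1,a_2]$ be the range of the coordinate $a$ on $\Gamma'$. Given a Lipschitz function $k$ with support in $(a_1,a_2)$, we set
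\[
f(z):=k(a)\chi(z),
\]
where $\chi\in C_c^\infty(B_\rho)$ equals $1$ on $B_{\rho/2}$. As $a$ is monotone along $\Gamma$, the function $k(a)$ vanishes on $\Gamma\setminus\Gamma'$. Thus $\Phi_t(z)=z+tf(z)$ acts on $\Gamma$ by
\[
(a,b)\mapsto(a+tk(a),b).
\]
For small $|t|$, the image is a monotone arc with the same endpoints. The surface energy is therefore unchanged, and \eqref{eq:second} holds for all $\psi$. Since $\psi$ can be chosen independently on the two sides, Lemma \ref{lem:inst} implies $\int_\Gamma k(a)^2\dd b=0$.

As $k$ is arbitrary, $b$ is constant on the part of $\Gamma'$ where $a_1<a<a_2$. Hence $\Gamma'$ consists of a horizontal segment, preceded and followed by segments in direction $e^{i\theta}$, where some of the three may reduce to points. This proves the assertion.
\end{proof}

\subsection*{Proofs of the auxiliary lemmas}

We denote the Poisson integral in $\Hp$ by $P[\,\cdot\,]$, and we fix $\kappa\in C_c^\infty(-1,1)$ with $0\le\kappa\le1$ and $\kappa=1$ on $[-\frac12,\frac12]$. We use the following fact. Let $h$ be harmonic near $\overline{B_1}\cap\Hp$, and suppose that $h(\cdot+i\eps)$ converges in $L^1(-1,1)$. Then $h-P[\kappa h]$ extends harmonically across $(-\frac12,\frac12)$ by odd reflection, and therefore
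\begin{equation}\label{eq:poisson}
\frac{h(\zeta)}{\im\zeta}=\frac1\pi\int_\R\frac{\kappa(s)h(s)}{|s-\zeta|^2}\dd s+O(1)\qquad\text{as }\zeta\to0 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:choice}]
Suppose that the integral is finite for some $j$ and one of the maps $g$. On a ray $\{\arg\zeta=t\}$ with $0<t<\pi$, we have $|s-\zeta|\ge|s|\sin t$ for all $s\in\R$. So \eqref{eq:poisson} gives $h_j(\zeta)\le C|\zeta|$ on this ray near $0$. Along with \eqref{eq:harnack} and $\theta<\pi$, this shows that $\arg g'\to j\theta$ along the ray. Hence the image of the ray leaves the origin in direction $e^{i(t+j\theta)}$.

If the lemma is false, the integral is finite for $j=0$ and one of the maps, and also for $j=1$ and one of the maps. These cannot be the same map. After a point reflection we may assume that the first is $g_+$ and the second is $g_-$. We choose $t=\theta/3$ for $g_+$ and $t=\pi-\theta/3$ for $g_-$. Then $\Omega^+$ contains a curve which leaves the origin in direction $e^{i\theta/3}$, and $\Omega^-$ contains one which leaves it in direction $e^{2i\theta/3}$. Near the origin, both curves are graphs over the positive half of the bisector, and the first lies below the second. This is impossible, since $\Omega^+$ is the supergraph and $\Omega^-$ is the subgraph of the same function.
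\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:inst}]
By a point reflection it suffices to treat $\Omega^+$. We write $g=g_+$ and compose $p$, $q$, $f$, and $\psi$ with $g$, without changing the notation. By conformal invariance, $\Q^+$ is given by the same formula \eqref{eq:second} in $\Hp$, where now
\[
p-iq=F'\circ g=\frac{(F\circ g)'}{g'} .
\]
This function is holomorphic, i.e., $\nabla p=(\nabla q)^\perp$. As $0$ is not degenerate, $(F\circ g)'$ is real and nonzero on $\R$ near $0$. Changing the sign of $u$ if necessary, we assume that it is positive there.

\emph{Step 1: Positivity of $q$.} After a dilation of $\Hp$, we may assume that $g$ maps $\overline{B_2\cap\Hp}$ into $U$ and that $(F\circ g)'>0$ on $[-2,2]$. On this interval, $q=(F\circ g)'h_0\ge0$. By the choice of the direction,
\begin{equation}\label{eq:infinite}
\int_{-1/2}^{1/2}\frac{q(s)}{s^2}\dd s=\infty .
\end{equation}
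Thus \eqref{eq:poisson} and Fatou's lemma give $q(\zeta)/\im\zeta\to\infty$ as $\zeta\to0$. After a further dilation, we have $q>0$ in $B_2\cap\Hp$.

Let $\sigma\in(0,\frac18)$, to be fixed below. We choose $\rho$ so small that, in the new coordinates, $f$ is supported in $B_\sigma$. Let $m(f)$ be the infimum of $\Q^+(f,\psi)$ over all $\psi\in H^1(\Hp)$ with support in $\overline{B_1}$. We will show that
\begin{equation}\label{eq:goal}
m(f)\le\Big(C-\frac1{8\pi}\int_{2\sigma<|s|<1/2}\frac{q(s)}{s^2}\dd s\Big)\int_\R f^2q\dd s,
\end{equation}
where $C$ is independent of $f$ and $\sigma$. By \eqref{eq:infinite}, the bracket is negative for small $\sigma$. Moreover, $\int_\R f^2q\dd s>0$ if $\int_\Gamma f^2\dd b>0$, since $g$ is absolutely continuous on $\R$ and $q>0$ a.e.\ where the tangent is not horizontal. So \eqref{eq:goal} implies the lemma.

\emph{Step 2: Reduction to smooth coefficients.} We have $m(f)=\|p\nabla f\|_{L^2}^2-\|\Pi Z\|_{L^2}^2$, where $\Pi$ is the orthogonal projection onto the gradients of the admissible functions $\psi$. If we replace $p$, $q$, $f$ by their translates $p(\cdot+i\eps)$, $q(\cdot+i\eps)$, $f(\cdot+i\eps)$, then both sides of \eqref{eq:goal} converge to their original values as $\eps\to0$. For the left-hand side this is the continuity of translations in $L^2$. For the right-hand side it follows from the convergence of $q(\cdot+i\eps)$ in $L^1(-1,1)$. It thus suffices to prove \eqref{eq:goal} for the translates, with $C$ independent of $\eps$. From now on, $p$ and $q$ are smooth up to the boundary, $q>0$ on $[-1,1]$, and $f$ is Lipschitz. The norms of $q$ in $L^1(-1,1)$ and in $L^1(B_1\cap\Hp)$ are bounded independently of $\eps$.

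\emph{Step 3: The test function.} From $\nabla p=(\nabla q)^\perp$ and $|Z|^2=(p^2+q^2)|\nabla f|^2$ we get
\[
Z=-\nabla(fp)+(\nabla(fq))^\perp,\qquad\Q^+(f,\psi)=\int_\Hp\big(|Z+\nabla\psi|^2-q^2|\nabla f|^2\big)\dd x .
\]
Let $V=P[fq]$, and let $V^*$ be its harmonic conjugate which vanishes at infinity, with $\nabla V^*=(\nabla V)^\perp$. We choose
\[
\psi:=fp-\chi V^*,
\]
where $\chi\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. In $B_{1/2}$ we have $Z+\nabla\psi=(\nabla(fq-V))^\perp$. Outside $B_{1/2}$ we have $Z+\nabla\psi=-\nabla(\chi V^*)$, and the conjugate Poisson formula gives there
\[
|V^*|^2+|\nabla V^*|^2\le C\Big(\int_\R|f|q\dd s\Big)^2\le C\int_\R f^2q\dd s .
\]
Since $V$ is harmonic and $fq-V$ vanishes on $\R$, we have $\int|\nabla(fq-V)|^2=\int|\nabla(fq)|^2-\int|\nabla V|^2$. Since $q$ is harmonic, we also have $\int|\nabla(fq)|^2=\int q^2|\nabla f|^2+\int_\R f^2q\,\partial_nq\dd s$, where $n$ is the outer normal. Altogether,
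\begin{equation}\label{eq:step3}
m(f)\le-\int_\Hp|\nabla V|^2\dd x+\int_\R f^2q\,\partial_nq\dd s+C\int_\R f^2q\dd s .
\end{equation}

\emph{Step 4: Cancellation of the boundary term.} We cannot bound $\partial_nq$ uniformly in $\eps$, but it cancels against a part of the first term in \eqref{eq:step3}. To see this, we use the ground state representation known from fractional Hardy inequalities, see \cite{FLS}. Let $q_1=P[\kappa q]$, so that $fq=fq_1$ on $\R$. Denoting values at a second point $\tilde s$ by a tilde, we have
\[
(fq_1-\tilde f\tilde q_1)^2=(f-\tilde f)^2q_1\tilde q_1+(q_1-\tilde q_1)(f^2q_1-\tilde f^2\tilde q_1).
\]
We insert this in Douglas' formula $\int_\Hp|\nabla V|^2=\frac1{2\pi}\iint(V-\tilde V)^2(s-\tilde s)^{-2}\dd s\dd\tilde s$, and we apply the polarized version of the same formula to the last term. This yields
\[
\int_\Hp|\nabla V|^2\dd x=\frac1{2\pi}\iint\frac{(f-\tilde f)^2\,q_1\tilde q_1}{(s-\tilde s)^2}\dd s\dd\tilde s+\int_\R f^2q\,\partial_nq_1\dd s .
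\]
The harmonic function $q-q_1$ vanishes on $(-\frac12,\frac12)$, and it is bounded in $L^1(B_1\cap\Hp)$ independently of $\eps$. By odd reflection, $|\partial_n(q-q_1)|\le C$ on $[-\frac14,\frac14]$. Hence \eqref{eq:step3} becomes
\[
m(f)\le-\frac1{2\pi}\iint\frac{(f-\tilde f)^2\,q_1\tilde q_1}{(s-\tilde s)^2}\dd s\dd\tilde s+C\int_\R f^2q\dd s .
\]
By Step 1, the integrand of the double integral is nonnegative. We keep only the set where $|s|<\sigma$ and $2\sigma<|\tilde s|<\frac12$. There we have $\tilde f=0$, $q_1=q$, $\tilde q_1=\tilde q$, and $(s-\tilde s)^2\le4\tilde s^2$. This gives \eqref{eq:goal} and concludes the proof.
\end{proof}

\end{document}
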